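\documentclass[final]{siamltex}
\usepackage{amsmath,amssymb}
\newtheorem{remark}{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\one}{\mathbf 1}

\title{Boundary Controllability and Stabilization of Quasilinear Hyperbolic
Systems with Zero Speeds using Lie Brackets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study boundary control of $n\times n$ quasilinear hyperbolic systems
$u_t+A(u)u_x=0$ in which any number of characteristic speeds may vanish, at the
equilibrium or identically. The linearization is then neither controllable nor
stabilizable. We prove that the system is locally exactly controllable, for $H^4$
data, if the columns of $A$ and their iterated Lie brackets span $\R^n$ at the
equilibrium. For analytic $A$ this condition is also necessary, and it is
equivalent to approximate controllability and to open-loop stabilizability. This
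answers a question of Coron, Glass and Wang. In the proof, a wave with a corner
crosses a second wave and copies its profile into the non-propagating components.
When first brackets suffice, we also construct an explicit sampled-data feedback
under which the $H^2$ norm of smooth solutions decays doubly exponentially.
\end{abstract}

\section{Introduction}
The subject of this paper is boundary control of $n\times n$ first-order
quasilinear hyperbolic systems in which some characteristic speeds are zero. Such
speeds occur in a gas at rest, in a channel at critical flow, and in media with
variables that stay attached to the material, such as entropy or residual stress.
No characteristic connects these variables to the boundary.

When the speeds stay away from zero, the local theory is well developed. Exact
controllability goes back to~\cite{cirina} and was established in general
in~\cite{lirao}. Coron, Vazquez, Krstic and Bastin~\cite{cvkb} used backstepping
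to stabilize $2\times2$ systems with arbitrary source terms in the $H^2$ norm.
Their result was extended to $n\times n$ systems in~\cite{hvdk}, and homogeneous
systems were stabilized in finite time in~\cite{cn}. In all these works the
linearization can already be steered to rest, and the nonlinearity is a
perturbation.

With a zero speed, exact controllability has been obtained by adding internal
controls~\cite{liyu,lirao2}, or for the propagating components
alone~\cite{wangyu}. The results on exponential stabilization assume that the
zero-speed part is damped~\cite{andrade,wangyao,yong}; without damping, asymptotic
stability has been proved for particular linear systems~\cite{huwang,wangyang}.
Control from the boundary alone is among the open problems listed
in~\cite{lirao3}. The work closest to ours is that of Coron, Glass and
Wang~\cite{cgw}. They prove exact controllability for strictly hyperbolic systems
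whose vanishing speed can be driven away from zero by the other waves. They then
ask whether boundary controllability is possible, even for special models, when a
speed is \emph{identically} zero~\cite[Remark~1.2]{cgw}.

We answer this question with a necessary and sufficient condition. At each fixed
$x$, a solution of $u_t+A(u)u_x=0$ is a trajectory of the finite-dimensional
system $\dot u=A(u)v$, with $v=-u_x$. Our main result, Theorem~\ref{th-main},
shows that for analytic $A$ this is the only obstruction: the PDE is locally
exactly controllable if and only if the columns of $A$ satisfy the rank condition
of the Chow--Rashevskii theorem. Two boundary signals thus achieve, at all points
$x$ at once, what an independent control at each point would achieve. The theorem
covers all strictly hyperbolic systems and all smoothly diagonalizable systems of
conservation laws, with any number of zero speeds. Where the condition fails,
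Theorem~\ref{th-orbit} describes which states can be joined near a generic
equilibrium. Unlike~\cite{cvkb}, we have no source term and we act at both ends.
Unlike~\cite{cgw}, we need smoother data than solutions; some loss is unavoidable
(Remark~\ref{rem-loss}).

The proof follows the return method~\cite{coron}. We move the state by simple
waves as in~\cite{cgw}, exchange the roles of $t$ and $x$ as
in~\cite{cirina,lirao}, and decompose derivatives along eigenvectors as
in~\cite{john}. It is classical that two crossing waves generate waves, and
singularities, in a third family~\cite{mr,rr}. The new point is that, if one of
them has a corner, the interaction reproduces the profile of the other in the
zero-speed field, up to an error that is small in the same norm. Our feedback law
combines a second-order expansion, in the spirit of~\cite{cc,crx}, with Moser's
smoothing iteration~\cite{moser}.

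Section~\ref{s-prob} sets up the problem. Section~\ref{s-feed} treats a model and
constructs the feedback law. The main results are stated in Section~\ref{s-main}
and proved in Section~\ref{s-proof}. Section~\ref{s-concl} discusses the
hypotheses and what remains open. Two appendices contain a well-posedness proof
and technical lemmas.

\section{Problem Statement}\label{s-prob}
Let $\Omega\subset\R^n$ be open and $A\in C^\infty(\Omega;\R^{n\times n})$. The
system to be controlled is
\begin{equation}\label{sys}
u_t+A(u)u_x=0,\qquad x\in[0,1],\ t\ge0 .
\end{equation}
Every constant $u^*\in\Omega$ is an equilibrium. Writing $[X,Y]=DY\,X-DX\,Y$, we
assume the following throughout.
\begin{itemize}
\item[(H1)] There are smooth real functions $\lambda_i$ and a smooth frame
$r_1,\dots,r_n$ with $Ar_i=\lambda_ir_i$.
\item[(H2)] If $\lambda_i=\lambda_j\ne0$ on an open set, then
$A[r_i,r_j]=\lambda_i[r_i,r_j]$ there.
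\end{itemize}
Both hold locally for strictly hyperbolic systems, and (H2) is automatic for
conservation laws (Lemma~\ref{lem-cons}). The speeds $\lambda_i$ may vanish and
change sign. Let $\ell_1,\dots,\ell_n$ be the dual frame. The controls are two
functions $c_0(t),c_1(t)\in\Omega$, which prescribe the incoming components:
\begin{equation}\label{bc}
\begin{aligned}
\ell_i(c_0)\,(u(t,0)-c_0)&=0&&\text{if }\lambda_i(c_0)>0,\\
\ell_i(c_1)\,(u(t,1)-c_1)&=0&&\text{if }\lambda_i(c_1)<0 .
\end{aligned}
\end{equation}
A \emph{trajectory} is a Lipschitz function satisfying (\ref{sys}) almost
everywhere. It is the only Lipschitz solution of (\ref{sys})--(\ref{bc}) that has
the same initial state and has its traces as controls (Lemma~\ref{lem-uniq}). It
is therefore enough to construct trajectories.

Call a trajectory \emph{$\eta$-small} if $\|u-u^*\|_{W^{1,\infty}}\le\eta$ on its
domain, and let $\mathcal V_\eps$ be the ball of center $u^*$ and radius $\eps$
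in $H^4(0,1)$. We consider three properties of (\ref{sys}) at $u^*$.
\begin{itemize}
\item[(C)] \emph{Local exact controllability.} For every $\eta>0$ there are
$\eps,T>0$ such that any $u_0\in\mathcal V_\eps$ is joined to any
$u_1\in\mathcal V_\eps$ by an $\eta$-small trajectory on $[0,T]$.
\item[(AC)] \emph{Local approximate controllability.} For every $\eta>0$ there is
$\eps>0$ such that $\eta$-small trajectories starting at any
$u_0\in\mathcal V_\eps$ come arbitrarily close in $L^2$ to any
$u_1\in\mathcal V_\eps$.
\item[(S)] \emph{Open-loop stabilizability.} For every $\eta>0$ there is $\eps>0$
such that each $u_0\in\mathcal V_\eps$ is the initial state of an $\eta$-small
trajectory converging exponentially to $u^*$ in $W^{1,\infty}(0,1)$.
\end{itemize}
Clearly (C) implies (AC) and (S). Any feedback giving local exponential $H^2$
stability, as in~\cite{cvkb}, also yields (S).

By (H1), $\sum_i\ell_i^T\ell_i$ is a symmetrizer. We use two standard facts on the
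Cauchy problem for (\ref{sys}) on the line~\cite{kato,majda}, for any fixed $T$.
\begin{itemize}
\item[(F1)] If $U_0-u^*$ is small in $H^2(\R)$, the solution $U$ exists for
$|t|\le T$, depends continuously on $U_0$ in $H^2$, and satisfies
$\|U(t)-u^*\|_{H^j}\le C_j\|U_0-u^*\|_{H^j}$ for every $j\ge2$.
\item[(F2)] Let $\bar U$ be a smooth solution on $[0,T]\times\R$, locally constant
for large $|x|$. If $U_0-\bar U(0)$ is small in $H^4(\R)$, then $U$ exists on
$[0,T]$ and $\|U(t)-\bar U(t)\|_{H^4}\le C\|U_0-\bar U(0)\|_{H^4}$.
\end{itemize}
Finally, $\mathcal E$ is a fixed linear extension operator from $[0,1]$ to
functions supported in $[-1,2]$, bounded in all the norms used below.

\section{Stabilization by interacting waves}\label{s-feed}
We start with an example that can be solved by hand, and then turn its mechanism
into a feedback law.

\subsection{A model system}
The conservation laws
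\begin{equation}\label{model}
y_t+y_x=0,\qquad z_t-z_x=0,\qquad v_t=(yz)_x
\end{equation}
have speeds $1,-1,0$. In the linearization at the origin, $v$ does not move. Take
a trajectory with $y=z=0$ at $t=0$ and at $t=T$. Then $y=Y(t-x)$ and $z=Z(t+x)$,
with $Y$ supported in $[0,T-1]$ and $Z$ in $[1,T]$, and
\begin{equation}\label{conv}
v(T,x)-v(0,x)=-2\int_\R Y'(s)Z(s+2x)\,ds .
\end{equation}
Let $T=11$, and let $Y'$ equal $\delta$ on $(2,6)$, $-\delta$ on $(6,10)$, and $0$
elsewhere. Let $Z=G'$, with $G\in W^{2,\infty}$ supported in $[1,5]$. The
right-hand side of (\ref{conv}) is then $2\delta\,G(2+2x)$. The corner of $Y$ has
copied an arbitrary profile into $v$.

\begin{remark}\em\label{rem-loss}
The right-hand side of (\ref{conv}) is $C^1$ if $Y,Z$ are Lipschitz, and $C^3$ if
$Y,Z\in H^2$. So Lipschitz solutions cannot bring all small Lipschitz data to
rest, and $H^2$ solutions cannot bring all small $H^2$ data to rest.
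\end{remark}

\subsection{Control law}
Let $u^*=0$, let $k=\dim\ker A(0)$, and let $\Pi$ be the projection onto
$\ker A(0)$ along the range of $A(0)$. In the rest of this section we assume:
\begin{itemize}
\item[(B)] There are $k$ pairs $(i_\nu,j_\nu)$, with $\lambda_{i_\nu}(0)$ and
$\lambda_{j_\nu}(0)$ distinct and nonzero, such that the vectors
$K_\nu=\Pi[r_{i_\nu},r_{j_\nu}](0)$ form a basis of $\ker A(0)$.
\end{itemize}
For $k=1$ and $n\ge3$ this is a generic condition. Put $\mu_i=1/\lambda_i(0)$ for
the nonzero speeds, $\kappa_\nu=\mu_{i_\nu}-\mu_{j_\nu}$, and $J=377$; we make no
attempt to optimize exponents. Fix an even $\varphi\in C_c^\infty(-1,1)$ with
integral $1$ and vanishing moments of orders $1,\dots,J$, and let
$\varphi_N=N\varphi(N\cdot)$.

Given a state $u_0$ with $\eps=\|u_0\|_{H^2}\in(0,1]$, write
$\Pi u_0=\sum_\nu v_\nu K_\nu$. By extending, integrating and cutting off, we get
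functions $g_\nu$, linear in $u_0$ and supported in a fixed interval, with
\[
g_\nu'(\kappa_\nu x)=-v_\nu(x)\ \text{ on }[0,1],\qquad
\|g_\nu\|_{H^{j+1}}\le C\|u_0\|_{H^j}\quad(j\le J).
\]
Set $N=\eps^{-1/60}$, $F=\eps^{1/2}\varphi_N$,
$G_\nu=\eps^{-1/2}\varphi_N*g_\nu$, and
\[
w(t,x)=\sum_{\nu=1}^k\Big(F(t-t_\nu-\mu_{i_\nu}x)\,r_{i_\nu}(0)
+G_\nu(t-t_\nu-\mu_{j_\nu}x)\,r_{j_\nu}(0)\Big).
\]
If $u_0=0$, set $w=0$. The times $t_\nu$ are fixed, independently of $u_0$, so that
the $k$ pairs of waves cross $[0,1]$ during disjoint compact subintervals of
$(0,\infty)$. Let $U$ solve (\ref{sys}) on the line with initial data
$U_0=\mathcal Eu_0+w(0,\cdot)$, which equal $u_0$ on $[0,1]$.

The control law has a period $T$. At each multiple $t'$ of $T$ it reads the state
$u_0=u(t',\cdot)$ and applies
\begin{equation}\label{law}
c_0(t'+t)=U(t,0),\qquad c_1(t'+t)=U(t,1),\qquad 0\le t\le T .
\end{equation}

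\subsection{Stability of the closed loop}
\begin{theorem}\label{th-feed}
Assume {\rm(B)}. There are $T,\eps_0,C>0$ such that the law (\ref{law}) is a
continuous function of the measured state on the ball $\|u_0\|_{H^2}\le\eps_0$,
and the following holds. If $u_0\in H^J$ lies in this ball and
$\|u_0\|_{H^2}^5\|u_0\|_{H^J}\le1$, then the closed-loop solution is global and
classical, and
\[
\|u(t,\cdot)\|_{H^2}\le C\,\|u_0\|_{H^2}^{\frac9{20}(6/5)^{\lfloor t/T\rfloor}} .
\]
\end{theorem}

\begin{proof}
We have $\|w(0)\|_{H^j}\le C\eps^{1/2}N^{j+1}$ for $j\le J$. Hence
$\|U_0\|_{H^2}\le C\eps^{9/20}$, the map $u_0\mapsto U_0$ is continuous in $H^2$,
and (F1) gives the continuity of the law. By Lemma~\ref{lem-uniq}, $u=U$ on
$[0,T]\times[0,1]$. The assumption on $u_0$ and interpolation give
\[
\|u_0\|_{H^J}\le\eps^{5/4}N^{J-2},\qquad \|u_0\|_{H^4}\le C\eps N^2,\qquad
\|U_0\|_{H^4}\le C\eps^{1/2}N^5 .
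\]
Let $U^1$ solve the linearized system with data $U_0$. Let $\mathcal Q[w]$ solve
\[
\mathcal Q_t+A(0)\mathcal Q_x=-(DA(0)w)\,w_x,\qquad \mathcal Q(0)=0,
\]
and define $\mathcal Q[U^1]$ likewise. By (F1) and linear energy estimates,
$\|U-U^1\|_{H^3}\le C\|U_0\|_{H^4}^2$, and then
$\|U-U^1-\mathcal Q[U^1]\|_{H^2}\le C\|U_0\|_{H^4}^3$. Also
$\|\mathcal Q[U^1]-\mathcal Q[w]\|_{H^2}\le C\eps N^2\cdot\eps^{1/2}N^5$. Thus
\[
\|U(T)-U^1(T)-\mathcal Q[w](T)\|_{H^2}\le C\eps^{3/2}N^{15}=C\eps^{5/4}.
\]

For large $T$ we have $U^1(T)=\Pi u_0$ on $[0,1]$. The source of $\mathcal Q[w]$
is a sum of products of two travelling waves, which we integrate along the
characteristic through $(T,x)$, $x\in[0,1]$. Suppose first that this
characteristic has nonzero speed. A product of waves with different speeds is
supported in a fixed compact set, which the characteristic misses for large $T$.
Distinct waves with the same speed have disjoint supports. The product of a wave
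with its own derivative either vanishes on the characteristic, or is an exact
derivative along it with zero end values. Hence $(\Id-\Pi)\mathcal Q[w](T)=0$ on
$[0,1]$.

Along a vertical line, only products of the two waves of one pair $(i,j)$
contribute. Differentiating $Ar_j=\lambda_jr_j$ gives
$\Pi(DA\,r_i)r_j=\lambda_j\Pi\,Dr_j\,r_i$ at $0$, and the same holds with $i,j$
exchanged. The contribution of the pair is therefore
\[
\int\big(\Pi Dr_jr_i\;F\,\partial_tG_\nu+\Pi Dr_ir_j\;G_\nu\,\partial_tF\big)dt
=K_\nu\int F\,\partial_tG_\nu\,dt
=K_\nu\,(\varphi_N*\varphi_N*g_\nu')(\kappa_\nu x).
\]
It differs from $-v_\nu K_\nu$ by at most
$CN^{2-J}\|u_0\|_{H^J}\le C\eps^{5/4}$ in $H^2$. For small $\eps_0$ we conclude,
using (F1) for the second bound, that
\[
\|u(T)\|_{H^2}\le C\eps^{5/4}\le\eps^{6/5},\qquad
\|u(T)\|_{H^J}\le C(\eps^{-5}+\eps^{1/2}N^{J+1})\le\eps^{-6}.
\]
So $u(T)$ satisfies the same assumptions as $u_0$. Since
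$\|u(t)\|_{H^2}\le C\eps^{9/20}$ on $[0,T]$, the theorem follows by iteration.
\end{proof}

\section{Controllability of the general system}\label{s-main}
Regard the columns of $A$ as vector fields on $\Omega$. Let
$\mathfrak g(u)\subset\R^n$ be the span at $u$ of these fields and all their
iterated brackets. The fields $\lambda_ir_i$ generate the same space. The
\emph{rank condition} is
\begin{equation}\label{larc}
\mathfrak g(u^*)=\R^n .
\end{equation}
Our main result is the following.

\begin{theorem}\label{th-main}
Assume {\rm(H1)} and {\rm(H2)}. If (\ref{larc}) holds, then (\ref{sys}) is
locally exactly controllable at $u^*$. If $A$ is real analytic, then (\ref{larc}),
{\rm(C)}, {\rm(AC)} and {\rm(S)} are equivalent.
\end{theorem}

Call a point \emph{regular} if, in some neighborhood of it, $\dim\mathfrak g$ is
constant and each of the functions $\lambda_i$ and $\lambda_i-\lambda_j$ is either
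identically zero or nowhere zero. Regular points form an open dense set. Near such
a point, with $m=\dim\mathfrak g$, the Frobenius theorem gives a submersion $I$
into $\R^{n-m}$ with $\ker dI=\mathfrak g$. Since $dI\,A=0$, the quantity
$I(u(t,x))$ does not depend on $t$. There is no other local obstruction.

\begin{theorem}\label{th-orbit}
Assume {\rm(H1)} and {\rm(H2)}, and let $u^*$ be regular. For every small $\eta>0$
there are $\eps,T>0$ such that two states $u_0,u_1\in\mathcal V_\eps$ are joined
by an $\eta$-small trajectory on $[0,T]$ if and only if
$I(u_0(x))=I(u_1(x))$ for all $x\in[0,1]$.
\end{theorem}

\begin{remark}\em
A rod with a rate-type constitutive law, with strain $e$, velocity $w$ and stress
$\sigma$ in $\R^2$, obeys
\[
e_t=w_x,\qquad w_t=\sigma_x,\qquad \sigma_t=M(e)w_x .
\]
Two of its six speeds are identically zero. Take
$M=\mathrm{diag}(1+e_2,\,4+e_1^2)$. Up to sign, the nonzero columns of $A$ are
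$\partial_{w_i}$ and $X_i=\partial_{e_i}+M_{ii}\partial_{\sigma_i}$, and
\[
[X_1,X_2]=2e_1\partial_{\sigma_2}-\partial_{\sigma_1},\qquad
[X_1,[X_1,X_2]]=2\partial_{\sigma_2}.
\]
Thus (\ref{larc}) holds at the origin, although (B) does not. Any small smooth
residual strain can be created or removed from the ends of the rod.
\end{remark}

\section{Proof of Theorems~\ref{th-main} and~\ref{th-orbit}}\label{s-proof}

\subsection{Preliminary definitions}
Until Section~\ref{ss-final}, $u^*$ is regular and we work in a small closed ball
$\mathcal B$ around it. Number the speeds so that $\lambda_1,\dots,\lambda_d$ do
not vanish and the other $k=n-d$ vanish identically. We may assume $d\ge1$, since
otherwise $A\equiv0$ and $I$ is injective. Put $\mu_l=1/\lambda_l$ for $l\le d$,
and $p=m-d$.

The map $dI$ sends $\ker A$ onto $\R^{n-m}$. We can therefore choose a frame
$e_1,\dots,e_k$ of $\ker A$ such that $dI\,e_\beta=0$ for $\beta\le p$ and
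$dI\,e_{p+1},\dots,dI\,e_k$ is the canonical basis. For a vector $X$, let $X^l$ be
its coordinate along $r_l$, and $X^0\in\R^k$ its coordinates along the $e_\beta$.

Denote by $|\cdot|_j$ the norm of $W^{j,\infty}(0,1)$. For $a$ near $u^*$ and a
small $b\in W^{2,\infty}(0,1;\R^k)$, let $S(a,b)$ be the steady state of
(\ref{sys}) defined by
\[
S'=\sum_\beta b_\beta(x)\,e_\beta(S),\qquad S(0)=a .
\]
The last $k-p$ components of $b$ form the derivative of $I(S)$.

Fix $\Lambda\ge1$ such that, on $\mathcal B$, $|\mu_l|\le\Lambda$ and
$2/\Lambda\le|\mu_i-\mu_l|\le\Lambda/2$ whenever $\lambda_i\not\equiv\lambda_l$.
Set $\tau=3\Lambda$ and $R=4\Lambda$. For $i,j\le d$ define a $k\times k$ matrix
and a vector by
\begin{equation}\label{HK}
H_i=-\big([r_i,e_1]^0,\dots,[r_i,e_k]^0\big),\qquad
K_{ij}=\tau^{-1}(\mu_i-\mu_j)\,[r_i,r_j]^0 .
\end{equation}
Since $dI\,r_i=0$ and $dI\,e_\beta$ is constant, the last $k-p$ rows of $H_i$ and
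of $K_{ij}$ vanish.

\subsection{Characteristic coordinates}
Fix $i\le d$. Let $\mathcal A=\{l\le d:\lambda_l\equiv\lambda_i\}$, let
$\mathcal P$ be its complement in $\{1,\dots,d\}$, and put
$\kappa_l=\mu_i-\mu_l$. Given a solution $U(t,x)$, label its $i$-characteristics
by the time $s$ at which they meet $x=0$:
\begin{equation}\label{theta}
u(s,x)=U(\theta(s,x),x),\qquad \theta(s,x)=s+\int_0^x\mu_i(u(s,x'))\,dx' .
\end{equation}
Write $U_t=\sum_{l\le d}w_lr_l$ and
$U_x=-\sum_{l\le d}\mu_lw_lr_l+\sum_\beta b_\beta e_\beta$. With $\rho=\theta_s$,
$W_l=\rho w_l$ for $l\in\mathcal A$, and $q_l=\kappa_lw_l$ for $l\in\mathcal P$,
we have $u_s=P$ and $u_x=Q$, where
\[
P=\sum_{l\in\mathcal A}W_lr_l+\rho\sum_{l\in\mathcal P}\kappa_l^{-1}q_lr_l,\qquad
Q=\sum_{l\in\mathcal P}q_lr_l+\sum_\beta b_\beta e_\beta .
\]
Let $(X_\alpha)$ be the frame $(r_1,\dots,r_d,e_1,\dots,e_k)$, let
$P_\alpha,Q_\alpha$ be the coordinates of $P,Q$ in it, and set
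$B=\sum_{\alpha,\alpha'}P_\alpha Q_{\alpha'}[X_\alpha,X_{\alpha'}]$. The identity
$u_{sx}=u_{xs}$ says that $\partial_xP_\alpha-\partial_sQ_\alpha$ are the
coordinates of $B$. We obtain
\begin{gather}
u_x=Q,\qquad \rho_x=D\mu_i\,P,\qquad W_{l,x}=B^l\quad(l\in\mathcal A),\label{eY}\\
q_{l,x}-\sigma_l\,q_{l,s}=f_l\quad(l\in\mathcal P),\qquad\qquad b_s=h,\label{eZ}
\end{gather}
where $\sigma_l=\kappa_l/\rho$, $h=-B^0$, and
$f_l=\sigma_l\big(B^l-q_l\kappa_l^{-1}D\mu_iP-q_l\,\rho\,D(\kappa_l^{-1})Q\big)$.
Denote
\[
Y=(u,\rho,W),\qquad Z=(q,b),\qquad V=(W,q).
\]
We will use constantly that \emph{$B$, $f_l$ and $h$ are bilinear in $V$ and $Z$,
$\rho_x$ is linear in $V$, and $u_x$ is linear in $Z$}, with coefficients that
are smooth functions of $(u,\rho)$.

We now reverse the construction and solve (\ref{eY})--(\ref{eZ}) on
$\R\times[0,1]$. The data are a point $a$, a number $\delta$, a label
$s_*\in\{-R,0\}$, and three functions: $b_*\in W^{2,\infty}(0,1;\R^k)$; a Lipschitz
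$\phi=(\phi_l)_{l\le d}$ supported in $[-\tau,\tau]$; and $g\in W^{2,\infty}(\R)$
supported in $[-1,2]$. If $g\ne0$ we also fix $j\in\mathcal P$. Set
\[
\eps=|b_*|_2+\|\phi\|_{W^{1,\infty}}+\|g\|_{W^{2,\infty}},\qquad
\omega=|\delta|+\eps,\qquad \bar W(s)=\frac\delta\tau\,\one_{(0,\tau)}(s).
\]
The $l$-characteristics solve $dx/ds=-1/\sigma_l$, where $\sigma_l$ is extended
outside $0\le x\le1$ by its value at the nearest endpoint. Let $\xi(s,x)$ be the
position at which the $j$-characteristic through $(s,x)$ meets the line $s=0$. We
impose
\begin{equation}\label{data}
\begin{gathered}
W_l(s,0)=\phi_l(s)+\one_{l=i}\bar W(s),\qquad
q_l(s,0)=\phi_l(s)+\one_{l=j}\,g'(\xi(s,0)),\\
\rho(s,0)=1,\qquad u_s=P\ \text{ on }x=0,\qquad u(s_*,0)=a,\qquad b(s_*,\cdot)=b_* .
\end{gathered}
\end{equation}
Thus the $i$-wave has corners along $s=0$ and $s=\tau$, and the $j$-wave is
prescribed through its values on the first corner. Let $\|\cdot\|$ be the largest
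of the $W^{1,\infty}$ norms on the three slabs $s<0$, $0<s<\tau$ and $s>\tau$. The
next result is proved in Appendix~\ref{s-wp}.

\begin{proposition}\label{pr-wp}
There are $c,C>0$ such that, if $|a-u^*|+\omega\le c$, then
(\ref{eY})--(\ref{data}) has a solution with these properties.
\begin{itemize}
\item[\rm(a)] $Z$ is Lipschitz on $\R\times[0,1]$, $V=0$ for $|s|\ge R$, and
\[
\|Z\|+\sum_{l\in\mathcal A}\|W_l-\one_{l=i}\bar W\|\le C\eps,\qquad
\|u-a\|+\|\rho-1\|\le C\omega .
\]
\item[\rm(b)] If $\phi=0$, then $\|q_l-\one_{l=j}\,g'(\xi)\|\le C\omega\eps$, and
$g'(\xi)=0$ for $|s|\ge2\Lambda$. The solution depends continuously on
$(a,\delta,b_*,g')$ for the sup norms.
\item[\rm(c)] Formula (\ref{theta}) defines a trajectory $U$ on $\R\times[0,1]$ with
$\|U-a\|_{W^{1,\infty}}\le C\omega$. It equals $S(u(\pm R,0),b(\pm R,\cdot))$ for
$\pm t\ge R+\Lambda$.
\item[\rm(d)] Let $\delta=0$, $g=0$ and $s_*=0$. For small $\eps$, any other
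solution on $\mathcal D=\{|s|\le2\Lambda-\Lambda x\}$ with the same data and with
$\|Y-(a,1,0)\|+\|Z\|=O(\eps)$ coincides with this one on $\mathcal D$.
\end{itemize}
\end{proposition}

\subsection{Analyzing the change in the zero-speed field}
Proposition~\ref{pr-wp} only shows that $b$ is Lipschitz. We now show that
$b_+=b(R,\cdot)$ has one more derivative, and we compute it.

The function $h$ is affine in $b$. Write $h=\mathcal Hb+h^0$, and let $\Phi$ solve
$\Phi_s=-\Phi\mathcal H$ with $\Phi(R,x)=\Id$. Set $\Phi_*=\Phi(s_*,\cdot)$.
Integrating $b_s=h$ gives
\begin{equation}\label{b0}
b_+=\Phi_*b_*+\int_{s_*}^R\Phi h^0\,ds .
\end{equation}
Differentiating $b_s=h$ in $x$ gives
$(b_x)_s=\mathcal Hb_x+\sum_lh_{q_l}q_{l,x}+h_YY_x$. We replace $q_{l,x}$ by
$\sigma_lq_{l,s}+f_l$ and integrate:
\begin{equation}\label{b1}
b_+'=\Phi_*b_*'+\sum_{l\in\mathcal P}\int_{s_*}^R\Theta_l\,q_{l,s}\,ds
+\int_{s_*}^R\Gamma\,ds ,
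\end{equation}
where $\Theta_l=\sigma_l\Phi h_{q_l}$ and
$\Gamma=\Phi\big(\sum_lh_{q_l}f_l+h_YY_x\big)$.

By Proposition~\ref{pr-wp}(a), $\|V\|\le C\omega$ and $\|Z\|\le C\eps$. The
bilinear structure then gives
\begin{gather*}
\|f_l\|+\|W_x\|+\|h_u\|+\|h_\rho\|\le C\omega\eps,\qquad \|h_W\|\le C\eps,\\
\|u_x\|+\|\rho_x\|+\|h_{q_l}\|\le C\omega,\\
\|\mathcal H-\bar WH_i(a)\|+\|h_{q_l}+\bar W\,[r_i,r_l]^0(a)\|\le C(\delta^2+\eps).
\end{gather*}
Hence $\|\Phi-\Id\|\le C\omega$ and $\|\sigma_l-\kappa_l(a)\|\le C\omega$. Using
$\omega^2\le2(\delta^2+\eps)$, we get
\begin{equation}\label{coef}
\|\Gamma\|\le C(\delta^2+\eps)\eps,\qquad
\|\Theta_l+\delta\,\one_{(0,\tau)}K_{il}(a)\|\le C(\delta^2+\eps).
\end{equation}
Applying Lemma~\ref{lem-stokes} on each slab, we conclude that, if $s_*=-R$,
\begin{equation}\label{b2}
\Big|\,b_+'-\Phi_*b_*'+\delta\sum_{l\in\mathcal P}K_{il}(a)
\big(q_l(\tau,\cdot)-q_l(0,\cdot)\big)\Big|_1\le C(\delta^2+\eps)\eps .
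\end{equation}
The same estimate holds if $s_*=0$ and $\delta=0$. These two cases give the two
tools we need.

\begin{proposition}\label{pr-step}
There are $c,C,T_0>0$ with the following property. Let $i,j\le d$, let $g$ be as
above, with $g=0$ if $\lambda_i\equiv\lambda_j$, and let
$\eps=|b|_2+\|g\|_{W^{2,\infty}}$. If $|a-u^*|+|\delta|+\eps\le c$, there is a
trajectory $U$ of duration $T_0$ from $S(a,b)$ to a steady state $S(a_+,b_+)$ with
$\|U-a\|_{W^{1,\infty}}\le C(|\delta|+\eps)$ and
\begin{gather}
|a_+-e^{\delta r_i}a|\le C\|g\|_{W^{2,\infty}},\label{stepa}\\
\big|\,b_+-b-\delta H_i(a)\,b-\delta\,g\,K_{ij}(a)\big|_2
\le C(\delta^2+\eps)\eps.\label{stepb}
\end{gather}
The pair $(a_+,b_+)$ depends continuously on $(a,\delta,b,g')$ for the sup norms.
\end{proposition}

\begin{proof}
Apply Proposition~\ref{pr-wp} with $\phi=0$, $s_*=-R$ and $b_*=b$, and take
$T_0=2(R+\Lambda)$. On $x=0$ we have
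$u_s=\bar Wr_i+\kappa_j^{-1}g'(\xi)r_j$, which gives (\ref{stepa}).

From $\Phi_*=\Id+\int\Phi\mathcal H\,ds$ we get
$|\Phi_*-\Id-\delta H_i(a)|_1\le C(\delta^2+\eps)$. Since $\xi(0,x)=x$,
Proposition~\ref{pr-wp}(b) gives
\[
|q_l(0,\cdot)-\one_{l=j}\,g'|_1+|q_l(\tau,\cdot)|_1\le C\omega\eps .
\]
So (\ref{b2}) bounds the derivative of the expression in (\ref{stepb}) in the norm
$|\cdot|_1$.

It remains to bound its value at $x=0$. There
$h^0=-\bar Wg'(\xi)\,[r_i,r_j]^0(u)$ and $\xi(s,0)=s/\kappa_j(a)+O(\omega)$. Since
$|\tau/\kappa_j(a)|\ge3$, the integral in (\ref{b0}) equals
\[
-\frac\delta\tau\,[r_i,r_j]^0(a)\int_0^\tau g'\Big(\frac s{\kappa_j(a)}\Big)ds
=\delta\,g(0)\,K_{ij}(a),
\]
up to $O(|\delta|\omega\eps)$.
\end{proof}

We call the trajectory of Proposition~\ref{pr-step} a \emph{step}. Note that
(\ref{stepb}) loses no derivative.

\begin{lemma}\label{lem-red}
If $\eps=\|u_0-u^*\|_{H^4}$ is small, there is a $C\eps$-small trajectory on
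$\R\times[0,1]$ that equals $u_0$ at $t=0$, and equals a steady state
$S(a_\pm,b_\pm)$ for $\pm t\ge T_0/2$, with $|a_\pm-u^*|+|b_\pm|_2\le C\eps$.
\end{lemma}

\begin{proof}
Let $U^0$ be the solution on the line with data $u^*+\mathcal E(u_0-u^*)$. By (F1)
and the equation, $\|U^0-u^*\|_{C^3}\le C\eps$ for $|t|\le R$. With $i=1$, it
defines a solution $(Y^0,Z^0)$ of (\ref{eY})--(\ref{eZ}) for $|s|\le\tau$, and
$\|V^0\|_{C^2}+\|Z^0\|_{C^2}\le C\eps$.

Let $\chi$ be a cutoff supported in $[-\tau,\tau]$ and equal to $1$ on
$[-2\Lambda,2\Lambda]$. Apply Proposition~\ref{pr-wp} with $\delta=0$, $g=0$,
$s_*=0$, $a=u_0(0)$, $b_*=b^0(0,\cdot)$ and $\phi=\chi V^0(\cdot,0)$. By (d), the
resulting trajectory equals $U^0$ on the image of $\mathcal D$. This image
contains $\{t=0\}$, because $|\theta-s|\le\Lambda x$. The bound on $b_+$ follows
from (a) and (\ref{b2}). The bound on $b_-=b(-R,\cdot)$ is obtained in the same
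way, with $-R$ in place of $R$.
\end{proof}

\subsection{Choice of the path}
One step changes $b$ freely in the single direction $K_{ij}$. To obtain all $p$
directions we act at several points of a path.

The fields $r_1,\dots,r_d$ are bracket generating on the $m$-dimensional level set
of $I$ through $u^*$. By Krener's lemma~\cite{krener}, there are indices
$i_1,\dots,i_m\le d$ and arbitrarily small times $t_1^*,\dots,t_m^*>0$ such that,
with
\[
E(t,a)=e^{t_mr_{i_m}}\cdots e^{t_1r_{i_1}}a ,
\]
the map $E(\cdot,u^*)$ has rank $m$ at $t^*$. Let $\gamma:[0,L]\to\mathcal B$,
$L=\sum_\alpha t_\alpha^*$, be the corresponding path from $u^*$. It satisfies
$\gamma'=r_{i(\varsigma)}(\gamma)$, where $i(\varsigma)=i_\alpha$ on the
$\alpha$th arc. Let
\[
\Psi'=H_{i(\varsigma)}(\gamma)\,\Psi,\qquad \Psi(0)=\Id .
\]

\begin{lemma}\label{lem-span}
There are distinct times $\varsigma_1,\dots,\varsigma_p$, interior to the arcs, and
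indices $j_\nu$ such that the vectors
$v_\nu=\Psi(\varsigma_\nu)^{-1}K_{i(\varsigma_\nu)j_\nu}(\gamma(\varsigma_\nu))$
form a basis of $\R^p\times\{0\}$.
\end{lemma}

\begin{proof}
The matrices $\Psi$ preserve $\R^p\times\{0\}$, so all the vectors
$\Psi^{-1}K_{i(\varsigma)j}(\gamma)$ lie in this space. It suffices to show that
they span it; the times can then be made distinct by continuity. Let a row vector
$\pi_0$ annihilate all of them. Put $\pi=\pi_0\Psi^{-1}$, and define a covector
along $\gamma$ by $\zeta(X)=\pi X^0$. We claim that, on each arc,
\begin{equation}\label{adj}
\frac d{d\varsigma}\,\zeta(X(\gamma))=\zeta([r_i,X](\gamma))
\end{equation}
for every field $X$ of the frame. For $X=e_\beta$ this is the equation
$\pi'=-\pi H_i$. For $X=r_j$ the left-hand side is zero. The right-hand side is
zero by the choice of $\pi_0$ if $\lambda_j\not\equiv\lambda_i$, and by (H2)
otherwise.

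By (\ref{adj}), $\zeta$ solves the adjoint equation $\zeta'=-\zeta\,Dr_i$. Hence
$\zeta(L)\,\partial E/\partial t_\alpha$ equals the value of
$\zeta(r_{i_\alpha})$ at the end of the $\alpha$th arc, which is zero. Since
$E(\cdot,u^*)$ has rank $m$, the covector $\zeta(L)$ annihilates
$\mathfrak g(\gamma(L))$, and in particular $e_1,\dots,e_p$. So $\pi(L)$, and
therefore $\pi_0$, annihilates $\R^p\times\{0\}$.
\end{proof}

The rank of $E$ has a second consequence. By the implicit function theorem, there
is a smooth map $t(a',a)$, defined near $(\gamma(L),u^*)$ and equal to $t^*$ at
that point, such that
\begin{equation}\label{ift}
E(t(a',a),a)=a'\qquad\text{whenever }I(a')=I(a).
\end{equation}

\subsection{Proof of Theorem~\ref{th-orbit}}
Only sufficiency needs proof. Fix $\gamma$ as above, within distance
$\min(\eta,c)/2$ of $u^*$. Constants may now depend on $\gamma$. By
Lemma~\ref{lem-red}, $u_0$ is joined to some $S(a_0,b_0)$ and some $S(a_1,b_1)$ is
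joined to $u_1$, where
\[
\eps_0:=|a_0-u^*|+|a_1-u^*|+|b_0|_2+|b_1|_2\le C\eps .
\]
Since $I$ is conserved, $I(a_0)=I(a_1)$ and $b_1-b_0$ takes values in
$\R^p\times\{0\}$. We must join $S(a_0,b_0)$ to $S(a_1,b_1)$.

Let $N$ be a large integer and $\psi\in W^{2,\infty}(0,1;\R^p)$. Assume that
$M:=\eps_0+|\psi|_2\le N^{-3}$. Starting from $S(a_0,b_0)$, we perform $2mN$ steps.

\emph{Going out.} For $\alpha=1,\dots,m$, we take $N$ steps with $i=i_\alpha$ and
$\delta=t_\alpha^*/N$. For large $N$, the times $\varsigma_\nu$ fall in different
steps. In the step containing $\varsigma_\nu$ we use $j=j_\nu$ and
$g=\mathcal E\psi_\nu/\delta$. In all other steps $g=0$. Let $a'$ be the value
reached at $x=0$. It satisfies $I(a')=I(a_1)$.

\emph{Coming back.} Let $t=t(a',a_1)$. For $\alpha=m,\dots,1$, we take $N$ steps
with $i=i_\alpha$, $\delta=-t_\alpha/N$ and $g=0$. By (\ref{stepa}) and
(\ref{ift}), the final value at $x=0$ is exactly $a_1$.

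Call the final state $S(a_1,\hat b(\psi))$. In the $p$ steps with $g\ne0$ we have
$\|g\|_{W^{2,\infty}}\le CNM\le CN^{-2}$. By (\ref{stepa}), the base points $a$ of
all steps are then within $CN^{-2}$ of the corresponding points of $\gamma$, and
$|t-t^*|\le CN^{-2}$. As long as $|b|_2\le N^{-2}$, the error in (\ref{stepb}) is
at most
\[
CN^{-2}|b|_2\ \text{ if }g=0,\qquad CN^{-2}(|b|_2+NM)\ \text{ in the $p$ other steps}.
\]
By induction $|b|_2\le CM\le N^{-2}$ throughout. So all the steps are defined, and
the errors add up to at most $CM/N$.

The products of the matrices $\Id+\delta H_i(a)$ are Euler approximations, with
error $O(1/N)$, of the resolvent of the equation for $\Psi$ along $\gamma$ and
back. The resolvent of the whole loop is $\Id$. The resolvent from
$\varsigma_\nu$ to the end of the loop is $\Psi(\varsigma_\nu)^{-1}$. Therefore
\begin{equation}\label{loop}
\Big|\,\hat b(\psi)-b_0-\sum_{\nu=1}^p\psi_\nu v_\nu\Big|_2
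\le\frac{C_1}N\,(\eps_0+|\psi|_2),
\end{equation}
with $C_1$ independent of $N$, $\psi$ and the data.

By conservation of $I$, the function $b_1-\hat b(\psi)$ takes values in
$\R^p\times\{0\}$. Lemma~\ref{lem-span} allows us to define $\mathcal T\psi$ by
\[
\sum_\nu(\mathcal T\psi)_\nu v_\nu=b_1-\hat b(\psi)+\sum_\nu\psi_\nu v_\nu ,
\]
and (\ref{loop}) gives
$|\mathcal T\psi|_2\le C_2\big(\eps_0+C_1N^{-1}(\eps_0+|\psi|_2)\big)$. Fix
$N\ge C_1(1+2C_2)$ large, and then $\eps$ so small that
$(1+2C_2)\eps_0\le N^{-3}$. Then $\mathcal T$ maps the ball
$\{|\psi|_2\le2C_2\eps_0\}$ into itself.

This ball is convex and compact in $C^1([0,1])$, and on it the $C^0$ and $C^1$
topologies coincide. So $\mathcal T$ is continuous by Proposition~\ref{pr-step}.
Schauder's theorem gives a fixed point, for which $\hat b(\psi)=b_1$. The resulting
trajectory has duration $(2mN+1)T_0$. It stays within $C/N$ of $\gamma$ and its
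derivatives are bounded by $C/N$, so it is $\eta$-small for large $N$.\qquad\endproof

\subsection{Proof of Theorem~\ref{th-main}}\label{ss-final}
\emph{Sufficiency.} The rank condition holds in a ball $\mathcal N$ around $u^*$ of
radius less than $\eta/3$. Choose a regular point $\bar u\in\mathcal N$. By the
Chow--Rashevskii theorem~\cite[Theorem~3.19]{coron}, $u^*$ is joined to $\bar u$ in
$\mathcal N$ by finitely many integral arcs of the fields $\pm\lambda_ir_i$. On a
nonconstant arc, $\lambda_i$ does not vanish. As in~\cite{cgw}, we follow these
arcs with simple waves.

After subdivision, each arc is a curve $z:[0,1]\to\mathcal N$ tangent to $r_i$, on
which $\lambda=\lambda_i\circ z$ satisfies $|\lambda|\ge\lambda_0>0$ and
$|\lambda'|\le\lambda_0/8$. Suppose $\lambda>0$; the other case is symmetric. Let
$\chi:\R\to[0,1]$ be smooth, equal to $1$ on $(-\infty,-1]$ and to $0$ on
$[0,\infty)$, with $|\chi'|\le2$. For $D\ge1$, solve
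\[
\vartheta_t+\lambda(\vartheta)\vartheta_x=0,\qquad \vartheta(0,x)=\chi(x/D).
\]
For $t\le T'=2D/\lambda_0$, the characteristic flow has derivative at least $1/2$.
So $\bar U=z(\vartheta)$ is a smooth solution of (\ref{sys}), with derivatives
$O(1/D)$. On $[0,1]$ it equals $z(0)$ at $t=0$ and $z(1)$ at $t=T'$. Fix $D$ large.
Applying (F2) to the data $\bar U(0)+\mathcal E(u_0-z(0))$, we steer any $u_0$
that is $H^4$-close to $z(0)$ to a state that is $H^4$-close to $z(1)$.

Doing this along each arc, we steer $u_0\in\mathcal V_\eps$, in a fixed time, to a
state within $C\eps$ of $\bar u$ in $H^4$. System (\ref{sys}) is invariant under
$(t,x)\mapsto(-t,1-x)$. So the same construction, applied to $u_1(1-\cdot)$, joins
a state within $C\eps$ of $\bar u$ to $u_1$. At $\bar u$ we have $m=n$, and
Theorem~\ref{th-orbit} joins these two states. This proves (C).

\emph{Necessity.} Let $A$ be analytic and $\dim\mathfrak g(u^*)<n$. By Nagano's
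theorem~\cite{nagano}, there is a submanifold through $u^*$, of dimension
$\dim\mathfrak g(u^*)$, to which the columns of $A$ are tangent. Write it locally
as $\{y=0\}$, with $y$ a submersion. Then $|Dy(u)A(u)|\le C|y(u)|$. Along an
$\eta$-small trajectory with $\eta$ small, $|\partial_ty(u)|\le C|u_x|\,|y(u)|$,
and so
\[
e^{-C\Xi(t)}|y(u_0(x))|\le|y(u(t,x))|\le e^{C\Xi(t)}|y(u_0(x))|,\qquad
\Xi(t)=\int_0^t\|u_x\|_{L^\infty}dt' .
\]
Let $a$ be a constant state near $u^*$ with $y(a)\ne0$. A trajectory starting at
$u^*$ stays in $\{y=0\}$ and cannot approach $a$, so (AC) fails. A trajectory
starting at $a$ cannot converge to $u^*$ with $\Xi$ bounded, so (S) fails. Since
(C) implies (AC) and (S), the four properties are equivalent.\qquad\endproof

\section{Concluding remarks}\label{s-concl}
For the systems (\ref{sys}), the assumption of nonzero speeds can be replaced by a
rank condition, and in the analytic case this condition is optimal. If it holds at
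every point of a connected $\Omega$, the argument of Section~\ref{ss-final} joins
neighborhoods of any two constant states.

Two restrictions cannot simply be dropped. The system
\[
y_t+y_x=0,\qquad z_t+z_x=0,\qquad v_t=zy_x-yz_x
\]
satisfies (H1) and (\ref{larc}), but not (H2). It is not controllable, because
$v_x+zy_x-yz_x$ is independent of $t$. Next, add the source $y^2+z^2$ to the last
equation of (\ref{model}). Between two states with $y=z=0$, the source contributes
$\|Y\|_{L^2}^2+\|Z\|_{L^2}^2$ to $\int_0^1v\,dx$, and the boundary fluxes remove at
most this amount. So $\int_0^1v\,dx$ cannot decrease. A criterion for systems with
source terms, as in~\cite{cvkb}, must therefore involve more than the columns of
$A$.

We have not found such a criterion, and we have not treated actuation at one end
with a reflecting condition at the other. Our exact controls are open-loop and
produce Lipschitz solutions; a continuous feedback with classical solutions is
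obtained only under (B). It would be interesting to construct one under
(\ref{larc}) alone.

\appendix

\section{Well-posedness in characteristic coordinates}\label{s-wp}
We prove Proposition~\ref{pr-wp} by the method of characteristics and a
contraction argument.

\subsection{Integral equations}
For a constant $M_0$ to be chosen, let $\mathcal X$ be the set of Lipschitz
functions $Z=(q,b)$ on $\R\times[0,1]$ with $\|Z\|\le M_0\eps$ and with $q=0$ on
$\mathcal O=\{|s|\ge\tau+\Lambda x\}$. It is complete for the sup norm. Put
$\omega'=|\delta|+M_0\eps$. If $\omega'$ and $|a-u^*|$ are small, the constants in
the estimates (\ref{Yb})--(\ref{Zb}) below do not depend on $M_0$.

Given $Z\in\mathcal X$, define $\rho(s,0)$, $W(s,0)$ and $u(s,0)$ by (\ref{data}),
using the trace of this $q$ in $P$. Then define $Y$ by the ordinary differential
equations (\ref{eY}). By Gronwall's lemma, applied to $Y$ and to its difference
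quotients in $s$ within a slab,
\begin{equation}\label{Yb}
\begin{gathered}
\|u-a\|+\|\rho-1\|+\|W\|\le C\omega',\\
\|W-W(\cdot,0)\|+\|f_l\|+\|h\|\le C\omega'M_0\eps .
\end{gathered}
\end{equation}
In particular $u\in\mathcal B$, $\rho\in[1/2,2]$ and
$1/\Lambda\le|\sigma_l|\le\Lambda$. If $(s,x)\in\mathcal O$, then $W(s,0)=0$ and
$W(s,\cdot)$ solves a homogeneous linear equation on $[0,x]$. So $V$, $f_l$ and
$h$ vanish on $\mathcal O$.

The function $1/\sigma_l$ is bounded, bounded away from zero, and uniformly
Lipschitz in $x$. Hence the $l$-characteristic $x_l(s';s,x)$ through $(s,x)$, and
the label $s_l(s,x)$ at which it meets $x=0$, are Lipschitz, uniformly for
$s'-s$ bounded. The jumps of $\sigma_l$ in $s$ play no role here. Define
$\tilde Z=(\tilde q,\tilde b)$ by
\begin{align}
\tilde q_l(s,x)&=\phi_l(s_l)+\one_{l=j}\,g'(\xi(s,x))
-\int_{s_l}^s\frac{f_l}{\sigma_l}\big(s',x_l(s';s,x)\big)\,ds',\label{iq}\\
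\tilde b(s,x)&=b_*(x)+\int_{s_*}^sh(s',x)\,ds'.\label{ib}
\end{align}
A fixed point of $Z\mapsto\tilde Z$ solves (\ref{eY})--(\ref{data}).

\subsection{Convergence of the successive approximations}
We have $g'(\xi)=0$ for $|s|\ge2\Lambda$, since then $|\xi-x|\ge2$. A
characteristic followed from a point of $\mathcal O$ toward $x=0$ stays in
$\mathcal O$. So $\tilde q=0$ on $\mathcal O$.

The Lipschitz norms of the integrals in (\ref{iq}) and (\ref{ib}) are controlled by
the sup norms of the integrands and of their $x$-derivatives. They are thus at
most $C\omega'M_0\eps$, and
\begin{equation}\label{Zb}
\|\tilde Z\|\le C_0\eps+C\omega'M_0\eps .
\end{equation}
Take $M_0=2C_0$. For small $c$ we then have $\tilde Z\in\mathcal X$.

Now compare two inputs $Z$ and two sets of data with the same $\phi$ and $s_*$.
Let $\eps$ and $\omega$ be bounds for both. Write $\Delta$ for differences and
$\|\cdot\|_\infty$ for sup norms. Gronwall's lemma gives
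\[
\|\Delta Y\|_\infty\le C\big(\|\Delta Z\|_\infty+|\Delta a|+|\Delta\delta|\big).
\]
The characteristics, $s_l$ and $\xi$ move by at most $C\|\Delta Y\|_\infty$. By
bilinearity,
$\|\Delta f_l\|_\infty+\|\Delta h\|_\infty\le
C(\omega\|\Delta Z\|_\infty+\eps\|\Delta Y\|_\infty)$. The functions composed with
the characteristics in (\ref{iq}) have Lipschitz constants $O(\eps)$. Therefore
\begin{equation}\label{contr}
\|\Delta\tilde Z\|_\infty\le C\omega\big(\|\Delta Z\|_\infty+|\Delta a|
+|\Delta\delta|\big)+\|\Delta g'\|_\infty+\|\Delta b_*\|_\infty .
\end{equation}
For small $c$ the map is a contraction, and its fixed point depends continuously
on the data. Together with (\ref{Yb}) and (\ref{iq}), this proves (a) and (b).

In the situation of (d), the integral equations at a point of $\mathcal D$ involve
only values in $\mathcal D$. So (\ref{contr}) holds with sup norms over
$\mathcal D$, and (d) follows.

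\subsection{Recovery of the trajectory}
On each slab, (\ref{eY})--(\ref{eZ}) say that
$\partial_xP_\alpha-\partial_sQ_\alpha$ are the coordinates of $B$. Since $u_x=Q$,
\[
(u_s-P)_x=Q_s-P_x=\sum_\alpha Q_\alpha\,DX_\alpha\,(u_s-P)
\]
almost everywhere. As $u_s=P$ on $x=0$, Gronwall's lemma gives $u_s=P$ throughout.
The function $\theta$ of (\ref{theta}) then satisfies $\theta_s=\rho$. So
$(s,x)\mapsto(\theta,x)$ is bi-Lipschitz, and $U$ is well defined and Lipschitz.
From $U_t=P/\rho$ and $U_x=Q-\mu_iU_t$ we get
\[
U_t=\sum_{l\le d}w_lr_l,\qquad
U_x=-\sum_{l\le d}\mu_lw_lr_l+\sum_\beta b_\beta e_\beta ,
\]
with $w_l=W_l/\rho$ on $\mathcal A$ and $w_l=q_l/\kappa_l$ on $\mathcal P$. Hence
$U$ solves (\ref{sys}). For $|s|\ge R$ we have $V=0$, so $u$ and $b$ do not depend
on $s$. Since $|\theta-s|\le\Lambda$, this proves (c).

\section{Technical results}
The first lemma accounts for the derivative gained in (\ref{b2}).

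\begin{lemma}\label{lem-stokes}
Let $\Theta$ and $q$ be Lipschitz on $[s_0,s_1]\times[0,1]$. Then
\[
\Big|\int_{s_0}^{s_1}\Theta\,q_s\,ds\Big|_1
\le C\,\|\Theta\|_{W^{1,\infty}}\|q\|_{W^{1,\infty}},
\]
where $C$ depends only on $s_1-s_0$.
\end{lemma}

\begin{proof}
For smooth functions, integration by parts gives
\[
\frac d{dx}\int_{s_0}^{s_1}\Theta q_s\,ds
=\big[\Theta q_x\big]_{s_0}^{s_1}+\int_{s_0}^{s_1}(\Theta_xq_s-\Theta_sq_x)\,ds .
\]
In general, approximate $\Theta$ and $q$ uniformly by smooth functions with
controlled Lipschitz norms. For each $x$ the derivatives $q_s(\cdot,x)$ converge
weakly, so the integrals converge.
\end{proof}

\begin{lemma}\label{lem-uniq}
Let $u$ be a trajectory. Any Lipschitz solution $\tilde u$ of
(\ref{sys})--(\ref{bc}) with $c_0=u(\cdot,0)$, $c_1=u(\cdot,1)$ and the same
initial state equals $u$.
\end{lemma}

\begin{proof}
The functions $z_i=\ell_i(u)(\tilde u-u)$ satisfy
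$\partial_tz_i+\lambda_i(u)\partial_xz_i=O(|z|)$. Hence
\[
\frac d{dt}\int_0^1|z|^2dx\le C\int_0^1|z|^2dx
-\sum_i\big[\lambda_i(u)z_i^2\big]_{x=0}^{x=1}.
\]
By (\ref{bc}) the boundary contribution is nonpositive, so $z=0$.
\end{proof}

The last lemma is due to Boillat~\cite{boillat}.

\begin{lemma}\label{lem-cons}
If $A$ is a Jacobian matrix and satisfies {\rm(H1)}, then {\rm(H2)} holds.
\end{lemma}

\begin{proof}
Let $\lambda_i=\lambda_j=\lambda$ on an open set. Differentiate $Ar_j=\lambda r_j$
along $r_i$ and $Ar_i=\lambda r_i$ along $r_j$, and subtract. Since
$(DA\,r_i)r_j=(DA\,r_j)r_i$, we get
\[
(A-\lambda)[r_i,r_j]=(D\lambda\,r_i)\,r_j-(D\lambda\,r_j)\,r_i .
\]
This vector lies in both the range and the kernel of the diagonalizable matrix
$A-\lambda$, so it is zero.
\end{proof}

\begin{thebibliography}{99}
\bibitem{andrade}{\sc G.~A. de Andrade, R.~Vazquez, I.~Karafyllis, and M.~Krstic},
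{\em Backstepping control of a hyperbolic PDE system with zero characteristic
speed states}, arXiv:2211.14290.

\bibitem{boillat}{\sc G.~Boillat}, {\em Chocs caract\'eristiques}, C. R. Acad. Sci.
Paris S\'er. A, 274 (1972), pp.~1018--1021.

\bibitem{cirina}{\sc M.~Cirin\`a}, {\em Boundary controllability of nonlinear
hyperbolic systems}, SIAM J. Control, 7 (1969), pp.~198--212.

\bibitem{coron}{\sc J.-M. Coron}, {\em Control and Nonlinearity}, AMS, 2007.

\bibitem{cc}{\sc J.-M. Coron and E.~Cr\'epeau}, {\em Exact boundary controllability
of a nonlinear KdV equation with critical lengths}, J. Eur. Math. Soc., 6 (2004),
pp.~367--398.

\bibitem{cgw}{\sc J.-M. Coron, O.~Glass, and Z.~Wang}, {\em Exact boundary
controllability for 1-D quasilinear hyperbolic systems with a vanishing
characteristic speed}, SIAM J. Control Optim., 48 (2009), pp.~3105--3122;
arXiv:0902.2568.

\bibitem{cn}{\sc J.-M. Coron and H.-M. Nguyen}, {\em Finite-time stabilization in
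optimal time of homogeneous quasilinear hyperbolic systems in one dimensional
space}, ESAIM Control Optim. Calc. Var., 26 (2020), 119.

\bibitem{crx}{\sc J.-M. Coron, I.~Rivas, and S.~Xiang}, {\em Local exponential
stabilization for a class of Korteweg--de Vries equations by means of time-varying
feedback laws}, Anal. PDE, 10 (2017), pp.~1089--1122.

\bibitem{cvkb}{\sc J.-M. Coron, R.~Vazquez, M.~Krstic, and G.~Bastin}, {\em Local
exponential $H^2$ stabilization of a $2\times2$ quasilinear hyperbolic system using
backstepping}, SIAM J. Control Optim., 51 (2013), pp.~2005--2035.

\bibitem{hvdk}{\sc L.~Hu, R.~Vazquez, F.~Di~Meglio, and M.~Krstic}, {\em Boundary
exponential stabilization of 1-dimensional inhomogeneous quasi-linear hyperbolic
systems}, SIAM J. Control Optim., 57 (2019), pp.~963--998.

\bibitem{huwang}{\sc L.~Hu and Z.~Wang}, {\em On boundary control of a hyperbolic
system with a vanishing characteristic speed}, ESAIM Control Optim. Calc. Var., 22
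(2016), pp.~134--147.

\bibitem{john}{\sc F.~John}, {\em Formation of singularities in one-dimensional
nonlinear wave propagation}, Comm. Pure Appl. Math., 27 (1974), pp.~377--405.

\bibitem{kato}{\sc T.~Kato}, {\em The Cauchy problem for quasi-linear symmetric
hyperbolic systems}, Arch. Rational Mech. Anal., 58 (1975), pp.~181--205.

\bibitem{krener}{\sc A.~J. Krener}, {\em A generalization of Chow's theorem and the
bang-bang theorem to nonlinear control problems}, SIAM J. Control, 12 (1974),
pp.~43--52.

\bibitem{lirao}{\sc T.~Li and B.~Rao}, {\em Exact boundary controllability for
quasi-linear hyperbolic systems}, SIAM J. Control Optim., 41 (2003),
pp.~1748--1755.

\bibitem{lirao2}{\sc T.~Li and B.~Rao}, {\em Exact controllability for first order
quasilinear hyperbolic systems with vertical characteristics}, Acta Math. Sci. Ser.
B, 29 (2009), pp.~980--990.

\bibitem{lirao3}{\sc T.~Li and B.~Rao}, {\em Exact controllability and exact
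observability for quasilinear hyperbolic systems: known results and open problems},
Ser. Contemp. Appl. Math. 15, Higher Education Press, 2010.

\bibitem{liyu}{\sc T.~Li and L.~Yu}, {\em Exact controllability for first order
quasilinear hyperbolic systems with zero eigenvalues}, Chinese Ann. Math. Ser. B,
24 (2003), pp.~415--422.

\bibitem{majda}{\sc A.~Majda}, {\em Compressible Fluid Flow and Systems of
Conservation Laws in Several Space Variables}, Springer, 1984.

\bibitem{mr}{\sc A.~Majda and R.~Rosales}, {\em Resonantly interacting weakly
nonlinear hyperbolic waves. I}, Stud. Appl. Math., 71 (1984), pp.~149--179.

\bibitem{moser}{\sc J.~Moser}, {\em A rapidly convergent iteration method and
non-linear partial differential equations. I}, Ann. Scuola Norm. Sup. Pisa, 20
(1966), pp.~265--315.

\bibitem{nagano}{\sc T.~Nagano}, {\em Linear differential systems with
singularities and an application to transitive Lie algebras}, J. Math. Soc. Japan,
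18 (1966), pp.~398--404.

\bibitem{rr}{\sc J.~Rauch and M.~Reed}, {\em Propagation of singularities for
semilinear hyperbolic equations in one space variable}, Ann. of Math., 111 (1980),
pp.~531--552.

\bibitem{wangyang}{\sc Z.~Wang and W.~Yang}, {\em Backstepping stabilization of a
hyperbolic system with a zero characteristic speed}, arXiv:2610.10835.

\bibitem{wangyao}{\sc Z.~Wang and W.~Yao}, {\em Boundary feedback stabilization of
quasilinear hyperbolic systems with zero characteristic speed}, 2025.

\bibitem{wangyu}{\sc Z.~Wang and L.~Yu}, {\em Exact boundary controllability for a
one-dimensional adiabatic flow system}, Appl. Math. J. Chinese Univ. Ser. A, 23
(2008), pp.~35--40.

\bibitem{yong}{\sc W.-A. Yong}, {\em Boundary stabilization of hyperbolic balance
laws with characteristic boundaries}, Automatica, 101 (2019), pp.~252--257.
\end{thebibliography}
\end{document}
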